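# The sharp Weyl constant in the universal bound for λ_k/λ_1

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Dirichlet Laplacian on any bounded open set in $\mathbb R^n$ we prove
$$\sqrt{\lambda_k/\lambda_1}\le A_nk^{1/n}+C_n,\qquad A_n=2\,\Gamma(1+n/2)^{2/n}/j_{n/2-1,1}.$$
The constant $A_n$ and the order of the remainder are both optimal. A stability term shows that nearly extremal sets nearly contain a ball with the same first eigenvalue. For the mean of the first $k$ eigenvalues we prove an explicit inequality, again with optimal leading constant and optimal order of remainder.

## 1. Introduction and results

Let $n\ge2$, and let $\Omega\subset\mathbb R^n$ be a bounded open set with Dirichlet eigenvalues $\lambda_1\le\lambda_2\le\cdots$. Put $\bar\lambda_k=(\lambda_1+\dots+\lambda_k)/k$ and $N(\lambda)=\#\{k:\lambda_k\le\lambda\}$. Let $\omega_n$ be the volume of the unit ball, and set
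$$j=j_{n/2-1,1},\qquad L=L_n=\frac{\omega_n}{(2\pi)^n},\qquad A_n=\frac1{j\,(L\omega_n)^{1/n}}=\frac{2\,\Gamma(1+n/2)^{2/n}}{j}.$$

### Previous results

With $H_n=2n/(j^2J_{n/2}(j)^2)$, Hermi [H] proved
$$\frac{\lambda_{k+1}}{\lambda_1}\le1+\Big(\big(1+\tfrac n2\big)H_nk\Big)^{2/n},\qquad \frac{\bar\lambda_k}{\lambda_1}\le1+\frac n{n+2}(H_nk)^{2/n}.\tag{1.1}$$
Cheng and Yang [CY] proved $\lambda_{k+1}/\lambda_1\le(1+4/n)k^{2/n}$, together with refinements. One of these, as quoted in [HH], is
$$\frac{\lambda_{k+1}}{\lambda_1}\le\Big(1+\frac4n\Big)\Big(1+\frac8{n+1}+\frac8{(n+1)^2}\Big)^{1/2}\Big(\frac k{n+1}\Big)^{2/n},\qquad k\ge n+1.\tag{1.2}$$
Harrell and Hermi [HH] proved
$$\frac{\bar\lambda_k}{\lambda_1}\le\frac{n+5}{2^{2/n}}\Big(\frac{n+4}{(n+1)(n+2)}\Big)^{1+2/n}k^{2/n},\qquad k\ge\frac{2(n+1)(n+2)}{n+4}.\tag{1.3}$$
For large $k$, (1.2) and (1.3) are the best published bounds that I know of. Recent work treats low eigenvalues [LTZ], consecutive ratios [HSZZ], and convex domains with non-sharp constants [F].

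For a *fixed* domain, Weyl's law and the Faber–Krahn inequality give $\lim k^{-2/n}\lambda_k/\lambda_1\le A_n^2$. Harrell and Hermi therefore single out $A_n^2$ as the ideal constant for a universal bound. The obstacle is that Weyl's law is not uniform in $\Omega$. The asymptotically sharp bounds of Harrell, Provenzano and Stubbe [HPS] have remainders that depend on the geometry of $\partial\Omega$.

### New results

We attain the ideal constant uniformly in $\Omega$. Define
$$\alpha(\Omega)=\inf\big\{|B\setminus\Omega|/|B| : B\text{ is a ball with }\lambda_1(B)=\lambda_1(\Omega)\big\}\in[0,1].$$

**Theorem 1.** There are $c_n,C_n>0$, depending only on $n$, such that for every bounded open $\Omega$ and every $k\ge1$,
$$\sqrt{\frac{\lambda_k}{\lambda_1}}\le A_n\Big(\frac{k}{1+c_n\alpha(\Omega)^2}\Big)^{1/n}+C_n\le A_nk^{1/n}+C_n.\tag{1.4}$$

In particular, $N(\lambda)\ge A_n^{-n}(\lambda/\lambda_1)^{n/2}-C_n'(\lambda/\lambda_1)^{(n-1)/2}$ for all $\lambda>0$.

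**Theorem 2.** For every bounded open $\Omega$ and every $k\ge1$,
$$\sqrt{\frac{\bar\lambda_k}{\lambda_1}}\le\sqrt{\frac n{n+2}}\;A_nk^{1/n}+1,\tag{1.5}$$
$$\Big(\frac{\lambda_{k+1}}{\lambda_1}\Big)^{1/3}\le\big(A_n^2k^{2/n}\big)^{1/3}+4^{1/3}.\tag{1.6}$$

**Sharpness.** The two-term Weyl law holds for the unit ball [I, SV]:
$$N(p^2)=L_n\omega_np^n-\tfrac14L_{n-1}\,n\omega_np^{n-1}+o(p^{n-1}).$$
For the ball this gives $\sqrt{\lambda_k/\lambda_1}=A_nk^{1/n}+b_n+o(1)$, where $b_n=\pi\omega_{n-1}/(2j\omega_n)>0$. Together with (1.4) and (1.5), this yields the following.

**Corollary.** As $k\to\infty$,
$$\sup_\Omega\frac{\lambda_k}{\lambda_1}-A_n^2k^{2/n}\asymp k^{1/n},\qquad \sup_\Omega\frac{\bar\lambda_k}{\lambda_1}-\frac n{n+2}A_n^2k^{2/n}\asymp k^{1/n}.$$
If the ratio $\lambda_k/\lambda_1$ of $\Omega_k$ is at least that of the ball, then $\alpha(\Omega_k)=O(k^{-1/(2n)})$.

The leading coefficients of $k^{2/n}$ compare as follows.

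| Bound | $n=2$ | $n=3$ | $n\to\infty$ |
|---|---|---|---|
| $\lambda_{k+1}/\lambda_1$: Hermi (1.1) | 5.133 | 3.832 | 1 |
| $\lambda_{k+1}/\lambda_1$: Cheng–Yang (1.2) | 2.134 | 1.732 | 1 |
| $\lambda_{k+1}/\lambda_1$: **this paper (optimal)** | **0.692** | **0.592** | $4/e^2$ |
| $\bar\lambda_k/\lambda_1$: Hermi (1.1) | 1.283 | 1.248 | 1 |
| $\bar\lambda_k/\lambda_1$: Harrell–Hermi (1.3) | 0.875 | 0.876 | 1 |
| $\bar\lambda_k/\lambda_1$: **this paper (optimal)** | **0.346** | **0.355** | $4/e^2$ |

In the plane, (1.5) beats (1.3) for all $k\ge9$. Combined with Yang's inequality $\lambda_{k+1}\le(1+4/n)\bar\lambda_k$ (see [CY]), it beats (1.2) for all $k\ge16$.

I do not determine the best value of $C_n$, and for the first few eigenvalues specialised known bounds remain better. The method does, however, strictly improve both inequalities in (1.1) for every $k$. Let $z(|x|)$ be the ground state of the unit ball, with $z(0)=1$. For $0<\rho<1$ define, on that ball,
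$$f_\rho=\min\{1,z(|x|)/z(\rho)\},\qquad M_\rho=Lj^n\|f_\rho\|^2,\qquad \eta_\rho=\frac{\|\nabla f_\rho\|^2}{j^2\|f_\rho\|^2}-1 .$$

**Proposition 3.** For all $k\ge1$ and $0<\rho<1$,
$$\frac{\lambda_{k+1}}{\lambda_1}\le1+\frac{n+2}n\eta_\rho+\Big(\frac{(1+n/2)k}{M_\rho}\Big)^{2/n},\qquad\frac{\bar\lambda_k}{\lambda_1}\le1+\eta_\rho+\frac n{n+2}\Big(\frac k{M_\rho}\Big)^{2/n}.$$
For small $\rho>0$, the right sides are strictly smaller than those in (1.1) for every $k$.

### Method

We use plane waves multiplied by a cutoff, as in [K, La, H, HPS]. Our cutoff is a truncated ground state, which we control by the level-set method of Talenti and Chiti [C]. This gives Theorem 2 and Proposition 3.

For Theorem 1 we split the cutoff into dyadic layers. A direct estimate would lose a logarithm, as in Courant's remainder estimate. We remove the logarithm by propagating waves only in the time direction that leads away from the boundary, an idea going back to Seeley [S] for smooth domains. Here there is no uniform boundary regularity. Its place is taken by an approximate distance function built from the ground state.

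### Conventions

The constants $c,C>0$ depend only on $n$, and $\|\cdot\|$ is the $L^2$ norm. Functions in $H_0^1(\Omega)$ are extended by zero.

It suffices to treat smooth connected $\Omega$. Indeed, take a component of $\Omega$ with first eigenvalue $\lambda_1(\Omega)$, and exhaust it by smooth connected domains $\Omega_i$. Then $\lambda_1(\Omega_i)\to\lambda_1(\Omega)$, $\lambda_k(\Omega_i)\ge\lambda_k(\Omega)$ and $\liminf\alpha(\Omega_i)\ge\alpha(\Omega)$, so all our inequalities pass to the limit.

By scaling we also assume
$$\lambda_1(\Omega)=\Lambda:=j^2.$$
Let $(u_k)$ be a real orthonormal eigenbasis with $u=u_1>0$.

## 2. Level sets of the ground state

The function $u$ is real analytic and nonconstant, so its level sets have measure zero. By Hopf's lemma its critical set is compact in $\Omega$. Hence it has only finitely many critical values [SS].

Define $R$ and $r(x)$ by $\omega_nR^n=|\Omega|$ and $\omega_nr(x)^n=|\{u>u(x)\}|$. Then $u=v(r)$, where $v$ is continuous and strictly decreasing on $[0,R]$ and $v(R)=0$. Outside a finite set, $v$ is smooth and $v'<0$. All differential identities below hold outside that set.

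The set $E_\rho=\{r<\rho\}$ has volume $\omega_n\rho^n$. Put
$$S(\rho)=n\omega_n\rho^{n-1},\qquad \kappa(\rho)=\frac1{S(\rho)}\int_{\{r=\rho\}}|\nabla r|,\qquad F(\rho)=\int_{E_\rho}u=\int_0^\rho vS,\qquad w=\frac{Sv}{\Lambda F}.$$
By the coarea formula, $\int_{\{r=\rho\}}|\nabla r|^{-1}=S$. The isoperimetric and Cauchy–Schwarz inequalities give $S^2\le|\partial E_\rho|^2\le\kappa S^2$. Thus $\kappa\ge1$.

The divergence theorem gives $-\kappa Sv'=\Lambda F$. Also $F\ge\omega_n\rho^nv$. Therefore
$$-\frac{v'}v=\frac1{\kappa w},\qquad w'=\frac{n-1}\rho w-\frac1\kappa-\Lambda w^2,\qquad 0\le w\le\frac n{\Lambda\rho},\qquad w(R)=0.\tag{2.1}$$
For the unit ball, $\kappa\equiv1$, and the corresponding functions are $z$, $F_0=\int_0^\rho zS$ and $w_0=Sz/(\Lambda F_0)=-z/z'$.

**Lemma 4.** We have $R\ge1$, and for $0<\rho<1$,
$$w(\rho)\ge w_0(\rho)+\int_0^\rho\Big(\frac t\rho\Big)^{n+1}\Big(1-\frac1{\kappa(t)}\Big)dt,\qquad w_0(\rho)\ge\frac{n(1-\rho^2)}{\Lambda\rho}.$$

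*Proof.* On $[0,\min(1,R)]$ let $Q=vF_0-zF$. Then $Q(0)=0$ and
$$Q'=v'F_0-z'F=\frac{\Lambda FF_0}S\Big(1-\frac1\kappa\Big)\ge0 .$$
If $R<1$, then $Q(R)=-z(R)F(R)<0$, a contradiction.

Next, $w-w_0=SQ/(\Lambda FF_0)$. Since $v$ and $z$ decrease, so do $F(t)/t^n$ and $F_0(t)/t^n$. Hence $(FF_0/S)(t)\ge(t/\rho)^{n+1}(FF_0/S)(\rho)$ for $t\le\rho$. Integrating $Q'$ gives the first inequality.

Let $j_k\ge j$ be the positive zeros of $J_{n/2-1}$. The product formula $z(\rho)=\prod_k(1-\Lambda\rho^2/j_k^2)$ and Rayleigh's identity $\sum_kj_k^{-2}=1/(2n)$ give
$$\frac1{w_0(\rho)}=\sum_k\frac{2\Lambda\rho}{j_k^2-\Lambda\rho^2}\le\frac{\Lambda\rho}{n(1-\rho^2)}.\qquad\square$$

For $0<\rho<1$ define
$$\phi_\rho=\min\{1,u/v(\rho)\}\in H_0^1(\Omega),\qquad X_\rho=\int_{\Omega\setminus E_\rho}\phi_\rho^2 .$$
Testing $-\Delta u=\Lambda u$ against $\phi_\rho/v(\rho)$ gives the second of the identities
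$$\|\phi_\rho\|^2=\omega_n\rho^n+X_\rho,\qquad\|\nabla\phi_\rho\|^2=\frac{S(\rho)}{w(\rho)}+\Lambda X_\rho .\tag{2.2}$$
By Lemma 4,
$$\|\phi_\rho\|^2\ge\omega_n\rho^n,\qquad\frac{\|\nabla\phi_\rho\|^2}{\|\phi_\rho\|^2}\le\max\Big\{\frac n{\rho w(\rho)},\Lambda\Big\}\le\frac\Lambda{1-\rho^2}.\tag{2.3}$$

## 3. Plane waves and the square root of the Laplacian

Let $P$ be the square root of the Dirichlet Laplacian. Its domain is $H_0^1(\Omega)$. Write $e_\xi(x)=e^{i\xi\cdot x}$ and $\xi=q\zeta$, with $q>0$ and $|\zeta|=1$.

**Lemma 5.** Let $a,b\in H_0^1(\Omega)$ be real, and let $W\in\mathbb R^n$ with $|W|\le1$. Then
$$\|(P-q)(ae_\xi)\|\le\|\nabla a\|,\tag{3.1}$$
$$\|(P-q)(ae_\xi)+i(\zeta\cdot W)\,be_\xi\|\le2\|\nabla a-bW\|+\frac2q\|\nabla b\|.\tag{3.2}$$

*Proof.* Put $\psi=ae_\xi$, and let $P_0=\sqrt{-\Delta}$ on $\mathbb R^n$. We first recall why $\langle\psi,P\psi\rangle\ge\langle\psi,P_0\psi\rangle$ (cf. [MN]). For $t>0$,
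$$\langle\psi,P^2(P^2+t)^{-1}\psi\rangle=\min_{f\in H_0^1(\Omega)}\big(\|\psi-f\|^2+t^{-1}\|\nabla f\|^2\big).$$
For $P_0$ the minimum is taken over the larger space $H^1(\mathbb R^n)$. The comparison now follows from $\sqrt x=\pi^{-1}\int_0^\infty x(x+t)^{-1}t^{-1/2}dt$.

Since $a$ is real, $|\hat a|^2$ is even. Hence $\langle\psi,P_0\psi\rangle=\int|\xi+y|\,|\hat a(y)|^2dy\ge q\|a\|^2$. Also $\|P\psi\|^2=\|\nabla a\|^2+q^2\|a\|^2$. Expanding $\|(P-q)\psi\|^2$ gives (3.1).

For (3.2), write $p_k=\sqrt{\lambda_k}$, $[f]_k=\int fe_\xi u_k$, $\beta=\zeta\cdot W$ and $G=\nabla a-bW$. Integration by parts gives
$$(p_k^2-q^2)[a]_k=\int e_\xi\nabla a\cdot(\nabla u_k-i\xi u_k)=\int e_\xi G\cdot\nabla u_k-iq[\zeta\cdot G]_k-[W\cdot\nabla b]_k-2iq\beta[b]_k .$$
Consequently
$$(p_k-q)[a]_k+i\beta[b]_k=\frac{\int e_\xi G\cdot\nabla u_k-iq[\zeta\cdot G]_k-[W\cdot\nabla b]_k+i\beta(p_k-q)[b]_k}{p_k+q}.$$
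The families $(\nabla u_k/p_k)$ and $(u_k)$ are orthonormal. By Bessel's inequality, and (3.1) applied to $b$, the four terms on the right have $\ell^2$ norms at most $\|G\|$, $\|G\|$, $\|\nabla b\|/q$ and $\|\nabla b\|/q$. $\square$

Fix $p>0$ and put $h=1/p$. Let $\Pi=\mathbf 1(P\le p)$. For bounded real $\chi\in H_0^1(\Omega)$ define
$$\mathcal N(\chi)=\sum_{\lambda_k\le p^2}\int\chi^2u_k^2=(2\pi)^{-n}\int_{\mathbb R^n}\|\Pi(\chi e_\xi)\|^2d\xi .\tag{3.3}$$
The second equality is Plancherel's theorem. Note that $\mathcal N$ is additive in $\chi^2$, and that $\mathcal N(\chi)\le N(p^2)$ if $|\chi|\le1$. By (3.1) and Chebyshev's inequality,
$$\|\Pi(\chi e_\xi)\|^2\ge\|\chi\|^2-\frac{\|\nabla\chi\|^2}{(p-|\xi|)^2}\qquad(|\xi|<p).\tag{3.4}$$

**Lemma 6.** If $\chi\ne0$ and $\sigma=\|\nabla\chi\|/\|\chi\|$, then
$$\mathcal N(\chi)\ge L\|\chi\|^2(p-2\sigma)_+^n\ge Lp^n\big(\|\chi\|^2-2nh\|\chi\|\|\nabla\chi\|\big).$$

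*Proof.* Let $Z$ be a positive random variable with $\mathbb P(Z>t)=\min\{1,\sigma^2/t^2\}$. Then $\mathbb EZ=2\sigma$. By (3.4),
$$\|\Pi(\chi e_\xi)\|^2\ge\|\chi\|^2\,\mathbb P(|\xi|\le p-Z).$$
Integrating in $\xi$ gives $\mathcal N(\chi)\ge L\|\chi\|^2\,\mathbb E(p-Z)_+^n$. Now apply Jensen's inequality and then Bernoulli's inequality. $\square$

## 4. Proofs of Theorem 2 and Proposition 3

Let $\phi=\phi_\rho$, $m=\|\phi\|^2$ and $\sigma^2=\|\nabla\phi\|^2/m$. We recall the averaging argument of [La, HPS]. Since $0\le\phi\le1$, Plancherel's theorem and Jensen's inequality give
$$\begin{aligned}\sum_l(\lambda-\lambda_l)_+&\ge(2\pi)^{-n}\int\langle\phi e_\xi,(\lambda-P^2)_+\phi e_\xi\rangle\,d\xi\\&\ge\frac m{(2\pi)^n}\int(\lambda-\sigma^2-|\xi|^2)_+\,d\xi=\frac{2Lm}{n+2}(\lambda-\sigma^2)_+^{1+n/2}.\end{aligned}\tag{4.1}$$
Take $\lambda=\lambda_k$. Restrict the last integral to $|\xi|^n\le k/(Lm)$ and drop the positive part. This gives
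$$\bar\lambda_k\le\sigma^2+\frac n{n+2}\Big(\frac k{Lm}\Big)^{2/n}.\tag{4.2}$$

*Proof of Theorem 2.* Put $a=\sqrt{n/(n+2)}\,A_nk^{1/n}$. By (2.3) and (4.2),
$$\frac{\bar\lambda_k}{\Lambda}\le\frac1{1-\rho^2}+\frac{a^2}{\rho^2}.$$
For $\rho^2=a/(1+a)$ the right side equals $(1+a)^2$. This is (1.5).

If $p<\sqrt{\lambda_{k+1}}$, Lemma 6 gives $k\ge Lm(p-2\sigma)_+^n$. With $b=A_nk^{1/n}$, (2.3) then yields
$$\sqrt{\frac{\lambda_{k+1}}{\Lambda}}\le\frac b\rho+\frac2{\sqrt{1-\rho^2}}.$$
For $\rho^2=b^{2/3}/(b^{2/3}+2^{2/3})$ the right side equals $(b^{2/3}+2^{2/3})^{3/2}$. This is (1.6). $\square$

*Proof of Proposition 3.* By (2.1) and Lemma 4, $-v'/v\le-z'/z$ on $(0,1)$. Thus $v(t)/v(\rho)\ge z(t)/z(\rho)$ for $\rho\le t\le1$, and so $m\ge\|f_\rho\|^2$. By (2.2), applied to $\Omega$ and to the ball,
$$0\le m(\sigma^2-\Lambda)=\frac Sw-\Lambda\omega_n\rho^n\le\frac S{w_0}-\Lambda\omega_n\rho^n=\Lambda\eta_\rho\|f_\rho\|^2 .$$
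Hence $\sigma^2\le\Lambda(1+\eta_\rho)$, and (4.2) gives the bound for $\bar\lambda_k$.

Put $y=\lambda_{k+1}/\Lambda-1>0$. At $\lambda=\lambda_{k+1}$ the left side of (4.1) is at most $k\Lambda y$. Therefore
$$\Big(\frac{(1+n/2)k}{M_\rho}\Big)^{2/n}\ge y\Big(1-\frac{\eta_\rho}y\Big)_+^{1+2/n}\ge y-\frac{n+2}n\eta_\rho ,$$
which is the bound for $\lambda_{k+1}$.

Finally, $z(t)=\Gamma(n/2)(2/(jt))^{n/2-1}J_{n/2-1}(jt)$ and $\int_0^1tJ_{n/2-1}(jt)^2dt=\frac12J_{n/2}(j)^2$. These give $Lj^n\int_{|x|<1}z^2=1/H_n$. As $\rho\to0$ we have $z(\rho)=1-\Lambda\rho^2/(2n)+O(\rho^4)$, so
$$M_\rho=H_n^{-1}\Big(1+\frac{\Lambda\rho^2}n+O(\rho^4)\Big),\qquad\eta_\rho=\|f_\rho\|^{-2}\int_{|x|<\rho}\Big(\frac z{z(\rho)}-1\Big)=O(\rho^{n+2}).$$
The gain of order $\rho^2k^{2/n}$ exceeds the loss $O(\rho^{n+2})$ for small $\rho$. $\square$

## 5. An approximate distance function

We turn to Theorem 1. From now on $p\ge p_0(n)\ge10$, and
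$$h=1/p,\qquad\rho_0=1-h,\qquad E=E_{\rho_0},\qquad\phi=\phi_{\rho_0},\qquad X=X_{\rho_0},\qquad D=w(\rho_0).$$
By Lemma 4 and (2.1),
$$ch\le D\le C,\qquad\int_{1/2}^{\rho_0}\Big(1-\frac1\kappa\Big)\le2^{n+1}D.\tag{5.1}$$
Fix $D_0=\min\{2^{-n-1}/10,\ n/(2\Lambda)\}$.

We use the quantitative Faber–Krahn inequality of Brasco, De Philippis and Velichkov [BDV]. It states that every open set $E$ of finite positive measure satisfies
$$|E|^{2/n}\lambda_1(E)-\omega_n^{2/n}\Lambda\ge c\,\inf_B\big(|E\triangle B|/|E|\big)^2,\tag{5.2}$$
where $B$ ranges over balls of volume $|E|$.

**Lemma 7.** If $D\le D_0$, there is a unit ball $B$ with $|B\setminus E|\le C\sqrt D$. In all cases, $\alpha(\Omega)^2\le CD$ and $D\le CX$.

*Proof.* Suppose $D\le D_0$. Let $t=v(\rho_0)$ and $f=(u-t)_+\in H_0^1(E)$. Then $\|\nabla f\|^2=\Lambda\|f\|^2+\Lambda t\int f$ and $\|f\|^2\ge(\int f)^2/|E|$. Moreover $\int f=F(\rho_0)-t|E|$ and $t|E|/F(\rho_0)=\Lambda\rho_0D/n$. Hence
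$$\lambda_1(E)\le\frac\Lambda{1-\Lambda\rho_0D/n}\le\Lambda(1+CD).$$
Since $|E|=\omega_n(1-h)^n$ and $h\le CD$, (5.2) provides the ball $B$. In particular $\alpha(\Omega)^2\le CD$. This last inequality is trivial when $D>D_0$.

By (2.1), $w'\ge-C_1$ on $[1/2,R]$, with $C_1=C_1(n)$. Since $w(R)=0$, the interval $[\rho_0,\rho_0+D/(2C_1)]$ lies in $(0,R)$, and $w\ge D/2$ on it. On this interval $-v'/v\le2/D$, so $v\ge e^{-1/C_1}v(\rho_0)$. Therefore
$$X=v(\rho_0)^{-2}\int_{\rho_0}^Rv^2S\ge cD.\qquad\square$$

In the rest of this section and in Section 6, assume $D\le D_0$. Place the origin at the centre of $B$. Define
$$s(x)=\int_{\max\{r(x),1/2\}}^{\rho_0}\frac{d\rho}{\kappa(\rho)}\quad(x\in E),\qquad s=0\ \text{ outside }E,\qquad V(x)=-\frac x{\max\{1,|x|\}}.$$

We can write $s=\Psi(u)$, where $\Psi$ is continuous and is constant on each side of $[v(\rho_0),v(1/2)]$. On that interval $\Psi'(v(\rho))=S(\rho)/(\Lambda F(\rho))$ is bounded. So $s$ is Lipschitz with compact support in $\Omega$. Also $\{s>0\}=E$, and $\max s\ge\frac12-h-2^{n+1}D>\frac14$ by (5.1).

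The field $V$ is 1-Lipschitz and $|V|\le1$. Moreover $-\operatorname{div}V$ equals $n$ in $B$ and is nonnegative outside $B$.

**Lemma 8.** For $D\le\ell\le1/4$, the layer $U_\ell=\{0<s<\ell\}$ satisfies
$$|U_\ell|\le C\ell,\qquad\int_{U_\ell}|\nabla s|^2\le C\ell,\qquad\int_{U_\ell}|\nabla s-V|^2\le C(\ell^2+D).$$

*Proof.* We have $U_\ell=\{\rho_1<r<\rho_0\}$, where $\rho_1>1/2$ and $\int_{\rho_1}^{\rho_0}\kappa^{-1}=\ell$. By (5.1) and the coarea formula,
$$|U_\ell|\le n\omega_n(\ell+2^{n+1}D),\qquad\int_{U_\ell}|\nabla s|^2=\int_{\rho_1}^{\rho_0}\frac S\kappa\le n\omega_n\ell.\tag{5.3}$$
This proves the first two claims.

For $0<t<\ell$ we have $|B\setminus\{s>t\}|\le|B\setminus E|+|U_\ell|\le C(\sqrt D+\ell)$. Therefore
$$\int_{U_\ell}\nabla s\cdot V=\int\min\{s,\ell\}(-\operatorname{div}V)\ge n\int_0^\ell|B\cap\{s>t\}|\,dt\ge n\omega_n\ell-C\ell(\sqrt D+\ell).$$
Expand $|\nabla s-V|^2$ and use (5.3). The terms $n\omega_n\ell$ cancel. What remains is at most $CD+C\ell(\sqrt D+\ell)\le C(\ell^2+D)$. $\square$

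## 6. The estimate for one layer

Fix a smooth nondecreasing function $\vartheta$ on $\mathbb R$, equal to $0$ on $(-\infty,1]$ and to $\pi/2$ on $[2,\infty)$. Put $g(t)=\sin\vartheta(t)\cos\vartheta(t/2)$. Then $g$ is smooth, is supported in $[1,4]$, and satisfies
$$g(t)^2=\sin^2\vartheta(t)-\sin^2\vartheta(t/2).\tag{6.1}$$

Lemma 6 would give an error $Ch$ on each dyadic layer. The next proposition gains a factor that is summable over the layers.

**Proposition 9.** Let $D\le\delta\le1/16$, $\chi=g(s/\delta)$ and $\varepsilon=\delta+D/\delta$. Then
$$\mathcal N(\chi)\ge Lp^n\big(\|\chi\|^2-Ch\,\varepsilon^{1/16}\big).$$

*Proof.* Put $m=\|\chi\|^2$. Lemma 8 and (5.1) give
$$m\le C\delta,\qquad\|\nabla\chi\|^2\le C/\delta,\qquad h/\delta\le C\varepsilon .\tag{6.2}$$
For any fixed $\varepsilon_0(n)>0$, the case $\varepsilon\ge\varepsilon_0$ follows from Lemma 6. So assume $\varepsilon<\varepsilon_0$, and set
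$$K=\varepsilon^{-1/16},\qquad T=K^3,\qquad\ell=(T+4)\delta,\qquad q_0=p-\frac1{K\delta},\qquad q_\pm=q_0\pm\frac K\delta .$$
We choose $\varepsilon_0<1$ so small that $\ell\le1/4$ and $q_-\ge p/2$. This is possible because $\ell\le5\varepsilon^{13/16}$ and $Kh/\delta\le C\varepsilon^{15/16}$.

**Step 1: localisation.** By rescaling a periodic partition of unity, choose real $\theta_\gamma\in C_c^\infty(\mathbb R^n)$ with
$$\sum_\gamma\theta_\gamma^2=1,\qquad\sum_\gamma|\nabla\theta_\gamma|^2\le C/\delta,\qquad\operatorname{diam}\operatorname{supp}\theta_\gamma\le C\sqrt\delta .$$
Only finitely many of the supports meet $\Omega$. Let $V_\gamma$ be the value of $V$ at some point of $\operatorname{supp}\theta_\gamma$. For $0\le t\le T$ put
$$a_{\gamma,t}=\theta_\gamma\,g(s/\delta-t),\qquad b_{\gamma,t}=\theta_\gamma\,g'(s/\delta-t).$$
Because $0\le t\le T$, these functions vanish outside $U_\ell$ and belong to $H_0^1(\Omega)$. Uniformly in $t$,
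$$|\delta\nabla a_{\gamma,t}-b_{\gamma,t}V_\gamma|+h|\nabla b_{\gamma,t}|\le C\,\mathbf 1_{U_\ell}\Big(\delta|\nabla\theta_\gamma|+|\theta_\gamma|\big(|\nabla s-V|+\sqrt\delta+\tfrac h\delta|\nabla s|\big)\Big).$$
Let $\mathcal E_\gamma$ be the $L^2$ norm of the right side. By Lemma 8 and (6.2),
$$\sum_\gamma\mathcal E_\gamma^2\le C\Big(\delta\ell+\ell^2+D+\frac{h^2}{\delta^2}\ell\Big)\le CT^2\delta\varepsilon .\tag{6.3}$$

Fix a unit vector $\zeta$ and define
$$\nu(q)=\sum_\gamma\|\Pi(\theta_\gamma\chi e_{q\zeta})\|^2\ge0 .$$
By (3.3), additivity and polar coordinates, it suffices to prove, uniformly in $\zeta$, that
$$\int_0^\infty\nu(q)q^{n-1}dq\ge\frac{mp^n}n-\frac{Cp^{n-1}}K.\tag{6.4}$$

**Step 2: propagation in one time direction.** Let $q\in[q_-,q_+]$, $\xi=q\zeta$, $Y=\delta(P-q)$ and $\beta_\gamma=\zeta\cdot V_\gamma$. For $0\le\tau\le T$ put
$$\psi_\gamma(\tau)=a_{\gamma,|\beta_\gamma|\tau}\,e_\xi .$$
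This is a $C^1$ curve in $H_0^1(\Omega)$. It starts at $\theta_\gamma\chi e_\xi$, and $\psi_\gamma'(\tau)=-|\beta_\gamma|\,b_{\gamma,|\beta_\gamma|\tau}\,e_\xi$.

Apply (3.2) with $a=\delta a_{\gamma,t}$, $b=b_{\gamma,t}$ and $W=V_\gamma$, where $t=|\beta_\gamma|\tau$. Since $q\ge p/2$, we obtain
$$\|\psi_\gamma'(\tau)\pm iY\psi_\gamma(\tau)\|\le C\mathcal E_\gamma .$$
Here $\pm$ is the sign of $\beta_\gamma$, and either sign may be used if $\beta_\gamma=0$. By Duhamel's formula,
$$\|\psi_\gamma(\tau)-e^{\mp i\tau Y}\psi_\gamma(0)\|\le C\tau\mathcal E_\gamma .$$

The number $\langle\psi_\gamma(0),\psi_\gamma(\tau)\rangle=\int a_{\gamma,0}\,a_{\gamma,|\beta_\gamma|\tau}$ is real and does not depend on $q$. The two numbers $\langle\psi_\gamma(0),e^{\pm i\tau Y}\psi_\gamma(0)\rangle$ are complex conjugates. So *both* lie within $C\tau\mathcal E_\gamma\|\theta_\gamma\chi\|$ of this real number.

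Taking the inner product linear in its second argument, define
$$\Phi_q(\tau)=\sum_\gamma\langle\psi_\gamma(0),e^{i\tau Y}\psi_\gamma(0)\rangle,\qquad\Phi(\tau)=\sum_\gamma\int a_{\gamma,0}\,a_{\gamma,|\beta_\gamma|\tau}.$$
Then $\Phi$ is real and independent of $q$. By Cauchy–Schwarz, (6.2) and (6.3),
$$|\Phi_q(\tau)-\Phi(\tau)|\le C\tau\,\delta T\sqrt\varepsilon\qquad(0\le\tau\le T).\tag{6.5}$$

**Step 3: frequencies near $p$.** Let $\mu(\tau)=K\sin(\tau/K)/(\pi\tau^2)$, so that $|\mu(\tau)|\le\min\{1/\tau,K/\tau^2\}$. We use the classical integral
$$\int_0^\infty\sin(\tau x)\mu(\tau)\,d\tau=\tfrac12\operatorname{sgn}(x)\min\{K|x|,1\}.$$
Since $K/T=K^{-2}$, it implies that for all real $x$,
$$\mathbf 1(x\le1/K)\ge\frac12-\frac1{K^2}-\int_0^T\sin(\tau x)\mu(\tau)\,d\tau .$$

Write $q=q_0+y/\delta$ with $|y|\le K$. Then $Y+y=\delta(P-q_0)$, so $\Pi=\mathbf 1(Y+y\le1/K)$. The spectral theorem and (6.5) give
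$$\begin{aligned}\nu(q)&\ge\frac m2-\frac m{K^2}-\int_0^T\operatorname{Im}\big(e^{i\tau y}\Phi_q(\tau)\big)\mu(\tau)\,d\tau\\&\ge\frac m2-\int_0^T\sin(\tau y)\Phi(\tau)\mu(\tau)\,d\tau-\frac{C\delta}{K^2}.\end{aligned}$$
In the last step we used $m\le C\delta$ and $T^2\sqrt\varepsilon=K^{-2}$.

The remaining integral is odd in $y$, so it disappears on integration over $|y|\le K$. Since $\nu\ge0$, we conclude that
$$\int_{q_-}^{q_+}\nu(q)q^{n-1}dq\ge q_-^{n-1}\int_{q_-}^{q_+}\nu(q)\,dq\ge q_-^{n-1}\frac{mK}\delta-\frac{Cp^{n-1}}K.\tag{6.6}$$

**Step 4: lower frequencies.** We have $\sum_\gamma\|\nabla(\theta_\gamma\chi)\|^2\le C/\delta$. By (3.4), $\nu(q)\ge m-C/(\delta(p-q)^2)$ for $q<p$. Since $p-q_-\ge K/\delta$,
$$\int_0^{q_-}\nu(q)q^{n-1}dq\ge\frac{mq_-^n}n-\frac{Cp^{n-1}}K.\tag{6.7}$$

Finally, $p-q_-=(K+K^{-1})/\delta$. Taylor's formula and (6.2) give
$$m\Big(\frac{p^n}n-\frac{q_-^n}n-q_-^{n-1}\frac K\delta\Big)\le Cp^{n-1}\Big(\frac1K+\frac{hK^2}\delta\Big)\le\frac{Cp^{n-1}}K.$$
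Adding (6.6) and (6.7) therefore proves (6.4). $\square$

## 7. Proof of Theorem 1

We claim that, for $p\ge p_0(n)$,
$$\mathcal N(\phi)\ge Lp^n\big(\|\phi\|^2-\tfrac12X-Ch\big).\tag{7.1}$$

Suppose first that $D\le D_0$. Let $\delta_*$ be the number of the form $2^lD$, $l\in\mathbb N$, that lies in $(1/16,1/8]$. Let $\mathcal D=\{D,2D,4D,\dots,\delta_*/2\}$, and set
$$\chi_{\rm out}=\phi\cos\vartheta(s/D),\qquad\chi_\delta=g(s/\delta)\quad(\delta\in\mathcal D),\qquad\chi_{\rm in}=\sin\vartheta(s/\delta_*).$$
By (6.1), and because $\phi=1$ where $s>0$,
$$\phi^2=\chi_{\rm out}^2+\sum_{\delta\in\mathcal D}\chi_\delta^2+\chi_{\rm in}^2 .$$
For each piece we bound the loss $\|\chi\|^2-\mathcal N(\chi)/(Lp^n)$ from above.

*The inner piece.* We have $\|\chi_{\rm in}\|^2\le|E|\le\omega_n$, and $\|\nabla\chi_{\rm in}\|\le C$ by Lemma 8. By Lemma 6 the loss is at most $Ch$.

*The layers.* By Proposition 9 their total loss is at most
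$$Ch\sum_{\delta\in\mathcal D}\big(\delta^{1/16}+(D/\delta)^{1/16}\big)\le Ch,$$
since both sums are geometric.

*The outer piece.* By (2.2) and Lemma 8 with $\ell=2D$,
$$\|\chi_{\rm out}\|^2\le X+CD,\qquad\|\nabla\chi_{\rm out}\|^2\le\Lambda X+C/D.\tag{7.2}$$
Since $ch\le D\le C$, Lemma 6 bounds the loss by
$$Ch\sqrt{(X+D)(X+1/D)}\le C\big(h+hX+\sqrt{hX}\big)\le\tfrac12X+Ch,$$
provided $p_0(n)$ is large enough.

Adding the losses proves (7.1) when $D\le D_0$. If $D>D_0$, then $\phi$ itself satisfies the two bounds in (7.2), by (2.2). The estimate for the outer piece, applied to $\phi$, then gives (7.1) directly.

Now $\|\phi\|^2=\omega_n(1-h)^n+X$, and $X\ge c\,\alpha(\Omega)^2$ by Lemma 7. So (7.1) gives
$$N(p^2)\ge\mathcal N(\phi)\ge L\omega_np^n\big(1+c_n\alpha(\Omega)^2-C_2/p\big)\qquad(p\ge p_0),$$
with $C_2=C_2(n)$. We may take $C_2\ge p_0$. For $p\ge C_2$ it follows that
$$N(p^2)\ge L\omega_n\big(1+c_n\alpha(\Omega)^2\big)(p-C_2)^n .$$
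Since $N(p^2)<k$ whenever $p<\sqrt{\lambda_k}$, we obtain
$$\sqrt{\lambda_k}\le\Big(\frac k{L\omega_n(1+c_n\alpha(\Omega)^2)}\Big)^{1/n}+C_2 .$$
Dividing by $\sqrt{\lambda_1}=j$ gives (1.4). $\square$
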